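\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{clm}{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{$C^0$-invariance of Legendrian contact homology in $P\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be an exact symplectic manifold with finite geometry at infinity. The stable tame isomorphism class of the contact homology DGA of a closed Legendrian submanifold of $P\times\R$ is shown to be preserved by contact homeomorphisms. The result holds in every dimension, with gradings and with coefficients in the group ring of the first homology, and requires no control of conformal factors. It extends the Legendrian isotopy invariance proved by Ekholm, Etnyre, and Sullivan.
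\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(P,d\theta)$ be an exact symplectic $2n$-manifold with finite geometry at infinity in the sense of \cite[Definition 2.1]{ees4}, and give $P\times\R$ the contact form $dz-\theta$. A closed Legendrian submanifold $L\subset P\times\R$ has a differential graded algebra (DGA) $\A(L)$, freely generated by its Reeb chords over $\kk[H_1(L)]$. Here $\kk=\Z$ if $L$ is given a spin structure, which for us includes an orientation, and $\kk=\Z_2$ is allowed for every $L$. Extending work of Chekanov \cite{Ch}, Ekholm, Etnyre, and Sullivan \cite[Theorem 1.1]{ees4} proved that the stable tame isomorphism class of $\A(L)$ is a Legendrian isotopy invariant. Their proof follows the DGA along a smooth family of Legendrian submanifolds. We show that the invariance survives $C^0$-limits, where no such family is known to exist.

By a \emph{contact homeomorphism} of $P\times\R$ we mean a homeomorphism which is a limit, uniformly on compact sets, of contactomorphisms each of which is compactly supported or contact isotopic to the identity.

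\begin{thm}\label{main.thm}
Let $\phi$ be a contact homeomorphism of $P\times\R$ and let $L$ and $L'=\phi(L)$ be closed Legendrian submanifolds. Then $\A(L)$ and $\A(L')$ are stable tame isomorphic as graded DGAs, where the coefficient rings are identified by $\phi_\ast\colon H_1(L)\to H_1(L')$. For $\kk=\Z$ this means that for each spin structure on $L$ there is a spin structure on $L'$ for which the statement holds.
\end{thm}

When the approximating contactomorphisms are supported in one compact set, $\phi(L)$ is automatically Legendrian if it is smooth \cite[Theorem A]{drs3}. We deduce Theorem \ref{main.thm} from a statement in which nothing is assumed away from $L$.

\begin{thm}\label{local.thm}
Let $L$ be a closed $n$-manifold, and let $\psi_i$ be contact embeddings into $P\times\R$ of a fixed neighborhood of the zero section $L\subset J^1(L)$. Suppose that they converge uniformly to a topological embedding $\phi$ and that $\phi(L)$ is a Legendrian submanifold. Then for all large $i$, the DGAs of $\psi_i(L)$ and $\phi(L)$ are stable tame isomorphic, in the sense of Theorem \ref{main.thm}.
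\end{thm}

The closest earlier results are the following. For $n=1$, Dimitroglou Rizell and Sullivan \cite{drs2} showed that $L$ and $\phi(L)$ are related by a contactomorphism. For $n>1$ they showed, under an augmentation hypothesis, that $\phi(L)$ is not loose \cite{drs3}. Asano, Ike, Kuo, and Li \cite{aikl} treated cosphere bundles and limits of globally defined contactomorphisms in the identity component. They proved that the Maslov class and the category of sheaves microsupported on $L$ are preserved, and deduced, through wrapped Fukaya categories and the surgery formula, a quasi-isomorphism of DGAs with loop space coefficients. Our results hold for every $P$ covered by \cite{ees4}, Weinstein or not. Their conclusion, stable tame isomorphism, is strictly stronger than quasi-isomorphism for abstract DGAs \cite[Remark 3.13]{en}, and for $n>1$ it appears to be new even in $\R^{2n+1}$.

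The proof uses holomorphic disks only. For large $i$, $\psi_i(L)$ is a satellite of $\phi(L)$, and standard neighborhoods of the two are nested in both directions, as observed in \cite{drs3}. We show that this forces the pattern of the satellite to have trivial DGA, and to have Floer homology of rank one with a cotangent fiber. We then link the satellite with a push-off of $\phi(L)$, and obtain from the link a DGA which is a stabilization of both DGAs in question.

Several ingredients have precedents. Matrices of chords appear for satellites of knots in \cite{nr}. The relation between two-copies and DGA homotopies is from \cite{nrssz}; see also \cite{eesa}. Assembling fiberwise Floer groups into a local system is familiar from work on nearby Lagrangians \cite{fss,ab,gu}, and a related generation theorem for augmented Legendrians in $1$-jet spaces is due to Liu \cite{liu}.

\begin{rmk}
We do not prove that $L$ and $\phi(L)$ are Legendrian isotopic. To our knowledge this is open for $n>1$. Nor do we treat loop space coefficients: the DGA considered here is that of \cite{ees4}, whose analytical results we use throughout.
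\end{rmk}

Section \ref{def.sec} collects the algebra and the facts about disks that we need, and reduces both theorems to a statement about satellites. Section \ref{pattern.sec} studies the pattern inside its $1$-jet space, and Section \ref{sat.sec} compares the two DGAs. Section \ref{app.sec} contains applications. Legendrian submanifolds called $L$ or $M$ are assumed connected until Remark \ref{link.rmk}.

\section{Contact homology and satellites}\label{def.sec}

In Subsection \ref{alg.sec} we give three criteria for stable tame isomorphism. In Subsection \ref{disk.sec} we state what we use from \cite{ees2,ees3,ees4}. In Subsection \ref{red.sec} we introduce reversible patterns and carry out the reduction.

\subsection{Cancelling generators}\label{alg.sec}

Our DGAs are free on finitely many generators over a central coefficient ring $\kk[H]$, with $H$ abelian. We write $\sim$ for stable tame isomorphism. The elementary automorphisms are $a\mapsto\pm ga+w$, where $g\in H$ and $w$ does not involve $a$. A DGA is \emph{triangular} if its generators are ordered so that the differential of each involves only earlier ones.

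\begin{lma}\label{top.lma}
Let $\B$ be obtained from $\A$ by adjoining as generators a basis of a finitely generated free graded $\kk$-module $V$. Suppose that $\pa v-dv\in\A$ for all $v\in V$, where $d\colon V\to V$ is an acyclic $\kk$-linear differential. Then $\B$ is tame isomorphic to a stabilization of $\A$.
\end{lma}

\begin{proof}
Since $\kk$ is $\Z$ or $\Z_2$, $V$ has a homogeneous basis of the form $\{e_i,de_i\}$, and every change of basis is a product of elementary ones. Replace the generator $de_i$ by $\pa e_i$.
\end{proof}

The next lemma is essentially Chekanov's \cite{Ch}.

\begin{lma}\label{bottom.lma}
Let $\B$ have generators $e_1,\pa e_1,\dots,e_r,\pa e_r,c_1,\dots,c_m$, where $\pa c_j$ involves no $c_i$ with $i\ge j$. Let $I$ be the ideal generated by the $e_i$ and $\pa e_i$. Then $\B$ is tame isomorphic to a stabilization of $\B/I$.
\end{lma}

\begin{proof}
Suppose that $c_1,\dots,c_{j-1}$ have been modified so as to generate a sub-DGA $\B'$. Together with the $e_i$ and $\pa e_i$ they generate a stabilization of $\B'$. As a complex this is $\B'\oplus I'$, where $I'$ is the ideal of the stabilizing generators, and $I'$ is acyclic. The $I'$-component of the cycle $\pa c_j$ is therefore $\pa y_j$ for some $y_j\in I'$. Replace $c_j$ by $c_j-y_j$ and continue.
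\end{proof}

The third criterion imitates the trading of cells in simple homotopy theory, using the cone construction of \cite{bl}.

\begin{lma}\label{trivial.lma}
Let $\A_0$ be a triangular $\Z$-graded DGA over $\kk$ whose unit $\kk\to\A_0$ is a quasi-isomorphism. Then $\A_0$ has a graded augmentation $\eps$. Suppose that the first generators of a triangular DGA $\A$ generate $\A_0\otimes\kk[H]$, and let $\A_\eps$ be obtained from $\A$ by substituting $\eps(a)$ for each generator $a$ of $\A_0$. Then $\A\sim\A_\eps$.
\end{lma}

\begin{proof}
We construct $\eps$ together with a map $h$ satisfying $h(uv)=h(u)\eps(v)+(-1)^{|u|}uh(v)$ and $\pa h+h\pa=\id-\eps$. If both are defined on the generators before $a$, then $\pa(a-h\pa a)=\eps(\pa a)$. A constant which is a boundary vanishes. Thus $\eps(\pa a)=0$, and the cycle $a-h\pa a$ can be written as $\eps(a)+\pa h(a)$ with $\eps(a)\in\kk$, zero unless $|a|=0$.

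After the substitution $a\mapsto a-\eps(a)$ we may assume that $\eps$ vanishes on generators. Then $I=\ker\eps\subset\A_0$ is acyclic, and it is a free left $\A_0$-module on the generators. Form $\hat\A$ by adjoining to $\A$ a generator $\hat a$ of degree $|a|+1$ for each generator $a$ of $\A_0$, with
\[
\pa\hat a=a-G(\pa a),\qquad G(wa)=(-1)^{|w|}w\hat a\quad(w\in\A_0).
\]
Then $\pa G+G\pa=\id$ on $I$ and $\pa^2=0$. Replacing each $a$ by $\pa\hat a$ is a tame substitution, so Lemma \ref{bottom.lma} gives $\hat\A\sim\A_\eps$.

It remains to show $\hat\A\sim\A$. Let $V=I/I^2$ be the linearized complex, with $da=\sum d_{aa'}a'$. We find a new module basis of $I$ of the form
\[
b_a\in a+\bigoplus_{a'<a}Ia',\qquad \pa b_a=\sum d_{aa'}b_{a'}.
\]
Indeed, given the earlier $b_{a'}$, the element $\pa a-\sum d_{aa'}b_{a'}$ is a cycle in $\bigoplus_{a'<a}Ia'$. This complex is filtered by copies of $I$, hence acyclic, and we subtract a primitive from $a$. Now $I\cong\A_0\otimes V$ contains $V$ as a direct summand, so $V$ is acyclic. The $G(b_a)$ are obtained from the $\hat a$ by a tame substitution, and $\pa G(b_a)=b_a-\sum d_{aa'}G(b_{a'})$. Lemma \ref{top.lma} applies.
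\end{proof}

\subsection{Disks and bifurcations}\label{disk.sec}

Let $\Pi\colon P\times\R\to P$ be the projection and $\ell(a)$ the length of a chord $a$. The differential of $\A(K)$ counts rigid $J$-holomorphic disks in $P$ with boundary on $\Pi(K)$, one positive puncture $a$, and negative punctures $b_1,\dots,b_m$. Such a disk has area $\ell(a)-\sum\ell(b_i)>0$. So $\A(K)$ is triangular, and the chords shorter than $l$ generate a sub-DGA $\A^{<l}$.

The monotonicity lemma \cite{sik} says that a disk passing through the center of a ball of small radius $r$ has area at least $\mathrm{const}\cdot r^2$, provided the ball meets the boundary condition in at most one embedded sheet of bounded geometry. In particular, suppose that a compact piece of a fixed sheet of $\Pi(K)$ keeps a definite distance from all other sheets. Then every disk whose boundary meets this piece has area at least some $\hbar>0$, independently of what $K$ looks like elsewhere. We call such a piece a \emph{barrier}. DGAs are always computed after a small perturbation making $K$ and $J$ admissible and generic in the sense of \cite{ees4}. The perturbation of $J$ can be taken $C^0$-small, so it does not affect these estimates, and we suppress it.

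We need the invariance theorem in the form in which it is proved in \cite[Section 2]{ees2}, \cite[Section 4.3]{ees3}, and \cite[Section 2.4]{ees4}; see also the summary in \cite[Section 3]{drs1}.

\begin{prop}\label{bif.prop}
After a small perturbation, the DGA of a path $(K_s,J_s)$ of closed Legendrian links and almost complex structures changes at finitely many moments, in one of two ways.
\begin{enumerate}
\item[(H)] It changes by an isomorphism $a\mapsto a+r\,g\,b_1\cdots b_m$, $r\in\kk$, where at that moment there is a holomorphic disk with positive puncture $a$, negative punctures $b_1,\dots,b_m$, and boundary class $g$.
\item[(B)] Two chords $a,b$ are born or die at a single degenerate chord. Where they exist, $\pa a=\pm b+v$ with $v$ involving only shorter chords. The DGA on the other side is the quotient by the ideal generated by $a$ and $\pa a$.
\end{enumerate}
\end{prop}

Let $K=K_0\cup\dots\cup K_r$ be an ordered link. A chord from $K_i$ to $K_j$ is \emph{pure}, \emph{forward}, or \emph{backward} according as $i=j$, $i<j$, or $i>j$. The letters of a word in $\pa a$ form a path of components with the same ends as $a$. Hence the backward chords generate a differential ideal, which we divide out.

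An \emph{augmentation} of $K$ will mean an augmentation of each component, with values in $\kk$ and sending $H_1$ to $1$. For $\kk=\Z$ it is required to vanish in odd degrees. Substitute these values for the pure chords. The words with one forward chord then make the span $C(K_i,K_j)$ of the chords from $K_i$ to $K_j$ into a complex over $\kk$. We call the disks defining it \emph{strips}. By $\pa^2=0$, the words with two forward chords give a chain map (up to sign)
\begin{equation}\label{mu.eq}
\mu\colon C(K_0,K_2)\to C(K_0,K_1)\otimes C(K_1,K_2).
\end{equation}

\begin{cor}\label{window.cor}
In Proposition \ref{bif.prop}, suppose that $l$ is never the length of a chord of $K_s$. Then the pairs $\A^{<l}\subset\A$ at the two ends are related by tame isomorphisms of pairs, stabilizations, and destabilizations. For a two-component link, each augmentation of $\A$ at one end has a partner at the other end for which the pairs of complexes $C^{<l}\subset C$ are homotopy equivalent. The same holds for $C^{<l}$ and augmentations defined only on $\A^{<l}$.
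\end{cor}

\begin{proof}
A move (H) preserves $\A^{<l}$ by the area formula. For (B), replace $b$ by $\pa a$ and apply Lemma \ref{bottom.lma}, ordering the chords by length. The element $y_j$ vanishes if $c_j$ is shorter than $b$. Otherwise it involves only chords shorter than $c_j$, and its words may be taken to be paths with the same ends as $c_j$. Finally, a stabilization adds to $C$ either nothing or an acyclic summand.
\end{proof}

In particular, the two properties ``$\A^{<l}\to\A$ is a quasi-isomorphism'' and ``every augmentation of $\A^{<l}$ extends to $\A$'' hold at one end if they hold at the other.

\subsection{Satellites and reversible patterns}\label{red.sec}

On $J^1(M)$ we use the form $dz-p\,dq$ and the contactomorphisms $s_t(q,p,z)=(q,tp,tz)$. A \emph{tube} is a set $\{|p|<r,\ |z|<r\}$. A contact embedding is \emph{strict} if it preserves contact forms. A Legendrian embedding of $M$ extends to a strict embedding of a tube.

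Suppose that two coorientation preserving contact embeddings of tubes have Legendrian isotopic restrictions to the zero section. Then they are contact isotopic after shrinking the tube. The isotopy can be taken strict if both are strict, and fixed on the zero section if they agree there. Indeed, the parametric neighborhood theorem reduces this to a germ $h$ fixing the zero section. As $t\to0$, $s_t^{-1}hs_t$ tends to $(q,\lambda p+z\,d\lambda,\lambda z)$ for a function $\lambda>0$ on $M$, and $\lambda=1$ in the strict case.

Let $j$ be a strict embedding of a tube and $K\subset J^1(M)$ a closed Legendrian link. For small $\eta$, $j(s_\eta K)$ is the \emph{satellite} of $j(M)$ with \emph{pattern} $K$. Its \emph{short} chords are those of $s_\eta K$, and have length $O(\eta)$. The other chords are \emph{long}, and their lengths are bounded below independently of $\eta$. These bounds are uniform for $K$ in a bounded region and $j$ in a compact family.

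In a coordinate chart of $L$, consider the Legendrian sphere
\[
\bigl\{(q,p,z)=(tx,\;x,\;t-\tfrac23t^3)\colon (x,t)\in\R^n\times\R,\ |x|^2+t^2=1\bigr\}\subset J^1(L),
\]
rescaled by $(q,p,z)\mapsto(rq,rp,r^2z)$ with $r$ small. We call it a \emph{meridian} $m$ of the zero section $L$. It is a standard unknot with one chord, of degree $n$. It is disjoint from $L$, and there is exactly one chord from $L$ to $m$.

\begin{dfn}\label{rev.dfn}
A closed Legendrian $\Lambda\subset J^1(M)$ is a \emph{reversible pattern} if the projection $\Lambda\to M$ is a homotopy equivalence and the following exist: tubes $U\subset J^1(L)$ and $V_0\subset V\subset J^1(M)$, a contact embedding $\psi\colon U\to J^1(M)$, and a meridian $m$ in a Darboux ball in $U$, such that
\begin{itemize}
\item $\Lambda=\psi(L)\subset V_0$ and $V\subset\psi(U)$;
\item $T=\psi(m)$ is contained in $V\setminus\overline{V_0}$ and lies over the interior of a ball in $M$.
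\end{itemize}
\end{dfn}

Precomposing with $(q,p,z)\mapsto(q,-p,-z)$ if necessary, we assume that $\psi$ preserves coorientation.

\begin{thm}\label{sat.thm}
Let $M\subset P\times\R$ be a closed Legendrian submanifold. Its satellite with a reversible pattern $\Lambda$ has DGA stable tame isomorphic to $\A(M)$. Coefficients are identified by the projection $\Lambda\to M$, and for $\kk=\Z$ the spin structure on $M$ is suitably chosen.
\end{thm}

This is proved in Sections \ref{pattern.sec} and \ref{sat.sec}.

\begin{proof}[Proof of Theorem \ref{local.thm}]
Put $M=\phi(L)$ and identify a neighborhood of it strictly with a tube $W\subset J^1(M)$. By invariance of domain $\phi$ is open. Choose in turn a tube $U$ with $\phi(\overline U)\subset W$, a tube $V$ with $\overline V\subset\phi(U)$, a meridian $m$ so small that $\phi(m)$ lies in $V$ over an open ball, and a tube $V_0\subset V$ whose closure misses $\phi(m)$.

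For large $i$ the conditions of Definition \ref{rev.dfn} hold with $\psi=\psi_i$. The inclusion $V\subset\psi_i(U)$ follows from the stability of local degree, and the other inclusions are open conditions. The projection of $\psi_i|_L$ to $M$ is homotopic to the homeomorphism $\phi|_L$. Since $s_t$ isotopes $\psi_i(L)$ to the satellite with pattern $\psi_i(L)$, Theorem \ref{sat.thm} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
Let $\phi_i\to\phi$. By Theorem \ref{local.thm}, $\A(\phi_i(L))\sim\A(L')$ for large $i$. It remains to see that $\phi_i|_L$ is Legendrian isotopic to the inclusion. This is clear if $\phi_i$ is contact isotopic to the identity. If it has compact support, translate $L$ in the $z$-direction until it is disjoint from the support, and return along the image of this isotopy under $\phi_i$.
\end{proof}

\section{The pattern in its $1$-jet space}\label{pattern.sec}

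Throughout this section $\Lambda\subset J^1(M)$ is a reversible pattern, $H=H_1(M)=H_1(\Lambda)$, and DGAs have coefficients in $\kk$. Subsection \ref{retract.sec} uses reversibility to compute two invariants. Subsections \ref{cluster.sec} and \ref{triangle.sec} describe the chords and small disks between a thin copy of $\Lambda$ and the graph of a function. Subsections \ref{rank.sec} and \ref{cocycle.sec} combine these to produce a cocycle joining $\Lambda$ to such a graph.

\subsection{A retraction argument}\label{retract.sec}

The sphere $T$ is a standard unknot, being the image of one under a contact embedding of a ball. It therefore has an augmentation; for $n=1$ we choose its spin structure accordingly.

\begin{prop}\label{retract.prop}
The unit $\kk\to\A(\Lambda)$ is a quasi-isomorphism. For every augmentation of $\Lambda\cup T$, the homology of $C(\Lambda,T)$ is $\kk$.
\end{prop}

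\begin{proof}
Let $K$ be $\Lambda$ or $\Lambda\cup T$, and put $\gamma=\psi^{-1}|_V$. Choose strict embeddings $j_1$ of a tube of $J^1(M)$ into $U$, and $j_2$ of a tube of $J^1(L)$ into $J^1(M)$, with $j_1|_M=\gamma|_M$ and $j_2|_L=\psi|_L$.

Fix $\rho>0$ so small that two conditions hold. First, a single number $l_2$ separates the short and long chords of $j_2s_\rho K'$ for all links $K'\subset U$. Second, $j_2s_\rho\gamma|_M$ is Legendrian isotopic to $\psi s_\rho\gamma|_M$. The latter is isotopic to $\psi\gamma|_M$, which is the zero section. Hence the strict embedding $j_3=j_2s_\rho j_1s_\rho^{-1}$ is isotopic to the inclusion through strict embeddings $j_{3,s}$ of some tube. For small $\eta$, a number $l_1<l_2$ separates the short and long chords of $j_{3,s}s_{\rho\eta}K$ for all $s$. Put
\[
K_3=j_2s_\rho(j_1s_\eta K)=j_3s_{\rho\eta}K,
\]
and consider $\A_1\subset\A_2\subset\A_3$, where $\A_3=\A(K_3)$ and $\A_i=\A_3^{<l_i}$ for $i=1,2$. Let $C_1\subset C_2\subset C_3$ be the corresponding complexes when $K=\Lambda\cup T$.

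Apply Corollary \ref{window.cor} to the isotopy $j_{3,s}s_{\rho\eta}K$. It ends at $s_{\rho\eta}K$, which has no long chords. Thus $\A_1\sim\A(K)$, the inclusion $\A_1\to\A_3$ is a quasi-isomorphism, every augmentation of $\A_1$ extends to $\A_3$, and $C_1\to C_3$ is a quasi-isomorphism.

For small $\eta$, the link $j_1s_\eta K$ is isotopic inside $U$ to $\gamma s_\eta K$, and so to $\gamma(K)$, which is $L$ or $L\cup m$. Apply Corollary \ref{window.cor} to the image of this isotopy under $j_2s_\rho$. If $K=\Lambda$, then $\A_2$ is equivalent to the DGA with no generators. If $K=\Lambda\cup T$, then $C_2$ is equivalent to a complex with one generator.

The isomorphism $H(\A_1)\to H(\A_3)$ factors through $H(\A_2)$. For $K=\Lambda$ this is $\kk\cdot1$, which proves the first statement. In the same way, the homology of $C(\Lambda,T)$ is a direct summand of $\kk$. It is nonzero because the number of generators is odd. Indeed, the half-cylinder swept out by translating $\Lambda$ upward has boundary $\Lambda$, so this number equals, modulo $2$, the intersection number of $\Lambda$ with a chain bounded by $T$. Taking the chain inside $\psi(U)$, we get the same number as for $L$ and $m$, namely $1$.
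\end{proof}

Since $H_1(\Lambda)\to H_1(T^\ast M)$ is an isomorphism, we can choose capping paths so that every capped chord of $\Lambda$ is null-homologous in $T^\ast M$. Then every disk has boundary class $0$. So $\A(\Lambda)$ is $\Z$-graded, and by Lemma \ref{trivial.lma} it has a graded augmentation.

\subsection{Clusters}\label{cluster.sec}

Write $\Lambda_\eta=s_\eta\Lambda$, and let $\Gamma_f$ be the $1$-jet of a positive function $f$ on $M$. A statement made \emph{for small $\eta$} is meant as follows. The data $\Lambda,f,J$ are fixed first, or range over compact families. The statement then holds for all sufficiently small $\eta$, all sufficiently small generic perturbations, and all augmentations. The part of $\Gamma_f$ over a compact set on which $df\neq0$ is a barrier, with $\hbar$ independent of $\eta$.

Let $f$ be Morse. For small $\eta$ each chord from $\Lambda_\eta$ to $\Gamma_f$ lies near a critical point $\sigma$ and has length $f(\sigma)+O(\eta)$. The chords near $\sigma$ form its \emph{cluster}. A strip between clusters at the same level has area $O(\eta)$, so barriers keep its boundary arc on $\Gamma_f$ near one critical point. Hence each cluster spans a complex $C_\sigma$. Filtering $C(\Lambda_\eta,\Gamma_f)$ by critical values gives the associated graded complex $\bigoplus C_\sigma$.

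Let $\tilde M\to M$ be the cover with group $H$. Lifting chords and strips gives a complex $\tilde C$ of free $\kk[H]$-modules. Equivalently, each strip is weighted by the class of its boundary arc on $\Gamma_f$. Each lift of $\sigma$ contributes one copy of $C_\sigma$.

\begin{lma}\label{filter.lma}
Let $f_s$, $0\le s\le1$, be positive functions, Morse at the ends. Suppose that $\{(s,q)\colon df_s(q)=0\}$ is a disjoint union of compact sets $S^1,\dots,S^r$, and that $f_s(q)\le f_s(q')$ whenever $(s,q)\in S^i$, $(s,q')\in S^j$, and $i<j$. For small $\eta$, the clusters in $S^1\cup\dots\cup S^i$ span a subcomplex $F^i$ at each end. Each augmentation at one end has a partner at the other end for which the filtered complexes are filtered homotopy equivalent.

The same holds for $\tilde C$. If $S^i$ is a path of nondegenerate critical points, the equivalence on $F^i/F^{i-1}$ respects the splitting according to lifts of this path.
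\end{lma}

\begin{proof}
Choose neighborhoods $O^i$ of the $S^i$ with disjoint closures. For small $\eta$ all chords lie over them, with lengths uniformly close to the critical values. A strip at any time $s$ from a chord over $O^i$ to one over $O^j$, $j>i$, would have area $o(1)$ and would cross the barrier over $\pa O^i$. So no such strip exists, rigid or not. Thus the differential and the moves (H) at forward chords respect the filtration. A move (H) at a pure chord only changes the augmentation.

Since $\Lambda_\eta$ does not move, a move (B) involves two forward chords over one $O^i$. It divides the complex by the span of $a$ and $da$, which is a filtered homotopy equivalence. For the last statement, strips between chords over $O^i$ have area $o(1)$, so their arcs on $\Gamma_{f_s}$ stay over a small ball.
\end{proof}

\subsection{Small triangles}\label{triangle.sec}

We say that $\Lambda$ is \emph{flat} over the origin of a chart of $M$ if, near that point, it consists of the $1$-jets of finitely many affine functions $h_b+p_b\cdot q$ with generic coefficients. This can be arranged over finitely many given points by a small Legendrian isotopy. First make the points regular values of the projection, then replace each sheet locally by its first order Taylor polynomial.

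Give $\R^{2n}\times\R$ the form $dz-y\,dx$, give $\R^{2n}$ its standard product complex structure, and put $E_\vartheta=\{y\cos\vartheta=x\sin\vartheta\}$.

\begin{lma}\label{triangle.lma}
Let $\mathcal E$ be a finite set of translates of planes $E_\vartheta$. Let $K_\eta$ be Legendrian links all of whose chords have length at least $\mathrm{const}\cdot\eta$. Suppose that $\Pi(K_\eta)$ meets a fixed standard ball about $0\in\R^{2n}$ in the union of the planes $\eta E$, $E\in\mathcal E$. Consider three of these sheets, with angles $\vartheta_0<\vartheta_1<\vartheta_2<\vartheta_0+\pi$, which are not concurrent in any coordinate plane $(x_j,y_j)$. Suppose that for $i<j$ there is a chord $a_{ij}$ from sheet $i$ to sheet $j$.

Then for small $\eta$ exactly one disk has positive puncture $a_{02}$ and negative punctures including $a_{01}$ and $a_{12}$. It has no further punctures, and it is rigid and transversely cut out.
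\end{lma}

\begin{proof}
After a rotation the sheets are $1$-jets of functions $Q_0,Q_1,Q_2$ which are sums of quadratic functions of one variable, with $Q_1-Q_0$ and $Q_2-Q_1$ strictly convex. Then
\[
\ell(a_{02})-\ell(a_{01})-\ell(a_{12})=\min(Q_2-Q_0)-\min(Q_1-Q_0)-\min(Q_2-Q_1).
\]
This is a sum of $n$ positive terms of order $\eta^2$, the areas of the triangles cut out in the coordinate planes. In particular these triangles are positively oriented, and there is no area left for another puncture.

Outside a ball of radius $O(\eta)$, the planes are at mutual distance at least $\mathrm{const}\cdot\eta$. A disk leaving the fixed ball would pass through the centers of at least $\mathrm{const}/\eta$ disjoint balls of radius $\mathrm{const}\cdot\eta$, each meeting at most one plane. By monotonicity its area would be at least $\mathrm{const}\cdot\eta$. So the disk stays in the fixed ball, and each of its coordinates is a holomorphic map with boundary on three lines. By the argument principle, that map is the Riemann map onto the triangle. Conversely, the product of these Riemann maps is a disk of the required kind. Its linearized operator is a sum of $n$ operators of rank one and index $0$, each of which is invertible.
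\end{proof}

The corresponding coefficient in $\pa a_{02}$ is therefore $\pm1$. It is unaffected by small perturbations, because disks of this area cannot break.

\subsection{The rank of a cluster}\label{rank.sec}

\begin{prop}\label{rank.prop}
Let $v$ be a global minimum of a positive Morse function $f$. For small $\eta$, $H(C_v)\cong\kk$.
\end{prop}

\begin{proof}
The statement does not depend on $(f,v)$. Any two such pairs are joined by a path along which $v_s$ is a nondegenerate global minimum: move $v$ by an isotopy, then interpolate linearly. Lemma \ref{filter.lma} applies with $S^1=\{v_s\}$. When the minimum is unique, $C_v=C^{<l}$ for a suitable $l$. So by Corollary \ref{window.cor} the statement is also independent of $J$, and of $\Lambda$ within its Legendrian isotopy class. We are free to choose these data.

Recall that $T$ lies over the interior of a ball $D\subset M$ and is disjoint from a tube containing $\Lambda$. After a small isotopy of $T$ we may assume the following. The projection $\Pi(T)$ meets the zero section transversely, and not at double points. The chords $t_1,\dots,t_r$ from $M$ to $T$ have lengths $\ell_1<\dots<\ell_r$ and lie over distinct points $q_1,\dots,q_r$. Near the end of $t_j$, $T$ is the fiber $\{q=q_j,\ z=\ell_j\}$. For the last condition, write $T$ locally in terms of a generating function of $p$, and cut that function off near $p=0$. Make $\Lambda$ flat over each $q_j$, and make $J$ standard near each $q_j$. For small $\eta$, the link $\Lambda_\eta\cup T$ is isotopic to the original link $\Lambda\cup T$.

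Let $f_0$ be a Morse function on $D$ whose global minima are the $q_j$, with $f_0=1+|q|^2$ near each of them, and which attains its maximum along the regular level $\pa D$. Put $l=\ell_r+1$. For small $\delta$, extend $\delta f_0$ to a Morse function $f$ on $M$ such that $\{f\le l\}$ is $D$ with a collar attached and all critical values outside $D$ exceed $l$. Then $\Gamma=\Gamma_f$ is disjoint from $T$. The chords from $\Gamma$ to $T$ are the $t_j$, shortened to length $\ell_j-\delta$.

Let $N=C^{<l}(\Lambda_\eta,\Gamma)$. Inside the ball $\{f\le l\}$, interpolate linearly between $f$ and a function whose only critical point there is $q_j$, keeping it fixed near $q_j$ and near the boundary. Apply Lemma \ref{filter.lma} with $S^1=\{q_j\}$, with $S^2$ the other critical points in the ball, and with $S^3$ the rest. It shows that each inclusion $C_{q_j}\to N$ is a quasi-isomorphism.

By the area formula, the map \eqref{mu.eq} for $\Lambda_\eta\cup\Gamma\cup T$ takes the form
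\[
\mu\colon C(\Lambda_\eta,T)\to N\otimes C(\Gamma,T),
\]
and it respects the filtrations of both sides by the index $j$. The $j$th graded piece on the left is spanned by the chords from the sheets $b$ of $\Lambda_\eta$ over $q_j$, which have lengths $\ell_j-\eta h_b$. On the right it is $N\otimes t_j$. A disk contributing to the map between these pieces has area $O(\eta)$. The barrier over a small sphere about $q_j$ therefore forces the image to lie in $C_{q_j}\otimes t_j$.

The chord of $C_{q_j}$ on sheet $b$ has length $\delta-\eta h_b+O(\eta^2)$. So the matrix of the map is triangular when the sheets are ordered by $h_b$. Its diagonal entries are $\pm1$ by Lemma \ref{triangle.lma}, with angles $0<\arctan2\delta<\pi/2$. Thus $\mu$ is a quasi-isomorphism on each graded piece, and hence a quasi-isomorphism.

By Proposition \ref{retract.prop}, $N\otimes C(\Gamma,T)$ has homology $\kk$. By the K\"unneth formula, $N$ has one-dimensional homology over every field which is a $\kk$-algebra. Therefore $H(C_{q_j})\cong H(N)\cong\kk$.
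\end{proof}

\subsection{The cocycle}\label{cocycle.sec}

A smooth triangulation of $M$ gives a handle decomposition, and so a positive Morse function $f$ with one critical point in each open simplex, of index equal to its dimension. We may take the critical value to be an increasing function of the index. For a suitable gradient-like field, two critical points of consecutive indices are joined by a flow line only if one simplex is a face of the other. In that case there is one such line, it is transverse, and it is homotopic into the larger simplex. We call such an $f$ \emph{simplicial}, and identify simplices with critical points.

The manifold $M$ is homotopy equivalent to $\Lambda$, so it is spin if $\Lambda$ is.

\begin{prop}\label{cocycle.prop}
The Maslov class of $\Lambda$ in $J^1(M)$ vanishes. Let $f$ be simplicial, let $\eta$ be small, and give $\Lambda_\eta$ a graded augmentation. Then, for a suitable normalization of the grading and a suitable spin structure on $\Gamma_f$ when $\kk=\Z$, there is a chain map of degree zero
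\[
\xi\colon C(\Lambda_\eta,\Gamma_f)\to\kk
\]
whose restriction to $C_v$ is a quasi-isomorphism for every vertex $v$.
\end{prop}

\begin{proof}
Let $\nu\colon H\to\Z$ be the Maslov class of $\Lambda$. It vanishes on the preimage of $\Lambda$ in $J^1(\tilde M)$. So $\tilde C$ is $\Z$-graded, and $g\in H$ shifts degrees by $\pm\nu(g)$. Filter $\tilde C$ by Morse index. The first page of the spectral sequence is $\bigoplus H(C_\sigma)$, the sum being over the simplices of $\tilde M$.

\begin{clm}
If $\dim\sigma=\dim\tau+1$, the component $d_{\sigma\tau}\colon H(C_\sigma)\to H(C_\tau)$ of the first differential is an isomorphism when $\tau$ is a face of $\sigma$, and is zero otherwise.
\end{clm}

Let $\bar\sigma,\bar\tau$ be the images in $M$. Lower $f$ slightly near $\bar\sigma$ and raise it slightly near $\bar\tau$, so that some interval of values contains these two critical points and no others. Apply Lemma \ref{filter.lma} with $S^2=\{\bar\tau\}$ and $S^3=\{\bar\sigma\}$, where $S^1$ and $S^4$ consist of the critical points which end up below and above the interval. The maps $d_{\sigma\tau}$ are the components of the connecting map $H(F^3/F^2)\to H(F^2/F^1)$. Up to isomorphism they are unchanged by this deformation, and by any further deformation within the interval that keeps just two nondegenerate critical points there, with $f(\bar\tau)\le f(\bar\sigma)$.

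If $\bar\tau$ is not a face of $\bar\sigma$, no flow line joins them. We may then deform until $f(\bar\tau)=f(\bar\sigma)$ \cite[Theorem 4.1]{mil}. Barriers now exclude all strips between the two clusters, so $d_{\sigma\tau}=0$.

If $\bar\tau$ is a face of $\bar\sigma$, the two points can be cancelled \cite[Theorem 5.4]{mil}. More precisely, there is a path of functions, changing only within the interval, along which they move together along the flow line and die in a cubic singularity \cite{cerf}. Take a small ball about the point of death. Its boundary gives a barrier with constant $\hbar$ for all times close to the moment of death. Stop just before that moment, when both points are in the ball and $f(\bar\sigma)-f(\bar\tau)<\hbar/2$.

Every strip in $F^3/F^1$ now has its arc on $\Gamma_f$ over the ball. So $F^3/F^1$ is a direct sum, over the lifts of the flow line, of the cones of maps $C_\sigma\to C_\tau$ with $\tau$ a face of $\sigma$. Continue the path through the death and apply Lemma \ref{filter.lma} with $S^2$ and $S^3$ merged. This shows that $F^3/F^1$ is acyclic, and the claim follows.

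By Proposition \ref{rank.prop}, each vertex cluster has homology $\kk$. By the claim and the connectedness of $\tilde M$, there is an integer $e$ such that every $H(C_\sigma)$ is $\kk$, in degree $e+\dim\sigma$. Since $H$ permutes the vertices of $\tilde M$, this gives $\nu=0$. For $\kk=\Z$, orient $\Gamma_f$ at the outset so that $e$ is even. Normalize the grading so that $e=0$.

The first page is concentrated in one row. So $\tilde C$ has no homology in negative degrees, and $H_0(\tilde C)$ is generated by the vertices of $\tilde M$, with one relation $v'=\kappa v$, $\kappa=\pm1$, for each edge $[v,v']$. Choosing generators downstairs and lifting them, we see that $\kappa$ is a cochain on $M$. The square of the first differential vanishes on each $2$-simplex, and by the claim this says exactly that $\kappa$ is a cocycle. Loops in $\tilde M$ are null-homologous in $M$, so the product of the signs along any of them is $+1$. Hence $H_0(\tilde C)\cong\kk$, and it is generated by any vertex. The group $H$ acts on it by a character $\chi\colon H\to\{\pm1\}$.

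The complex $\tilde C$ is a bounded complex of free $\kk[H]$-modules with no homology in negative degrees. Its $0$-cycles are therefore a direct summand, and there is an equivariant chain map $\tilde C\to H_0(\tilde C)$ inducing the identity on $H_0$. This is the same as a chain map to $\kk$ from $C(\Lambda_\eta,\Gamma_f)$, once each strip has been weighted by the value of $\chi$ on its arc on $\Gamma_f$. Introducing these weights amounts to changing the spin structure of $\Gamma_f$ by $\chi$; see \cite[Theorem 4.29]{ees3} and \cite[Section 4.4]{ees4}.
\end{proof}

\section{The DGA of the satellite}\label{sat.sec}

We now prove Theorem \ref{sat.thm}. In Subsection \ref{link.sec} we link the satellite with a push-off of $M$ and identify the short part of the DGA of this link. In Subsection \ref{cyl.sec} we use $\xi$ to cancel the long chords in two different ways.

\subsection{The link and its short chords}\label{link.sec}

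Isotope $M\subset P\times\R$ so that it is chord generic and its chords have distinct lengths. Let $c^-$ and $c^+$ be the initial and final points of a chord $c$. Near $\Pi(c)$ choose Darboux coordinates in which the branches through $c^-$ and $c^+$ are $\{y=0\}$ and $\{x=0\}$, and let $J$ be standard in these coordinates. Choose a strict embedding $j$ of a tube which covers a symplectic immersion $\iota$ of a disk bundle $\D\subset T^\ast M$, with
\[
\iota(q,p)=(q,p)\ \text{ near }c^-,\qquad \iota(q,p)=(-p,q)\ \text{ near }c^+.
\]
Take $\D$ so thin that $\iota(\D)$ is a plumbing which deformation retracts onto $\Pi(M)$. Extend $\iota^\ast J$ from $\D$ to $T^\ast M$.

Make $\Lambda$ flat over all the points $c^\pm$. Let $f_0$ be a simplicial function which has these points among its vertices and equals $1+|q|^2$ near each of them. Put $f=\delta f_0$. We first choose $\delta$ small and generic, and then $\eta$ small. Consider the ordered link
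\[
K=K_0\cup K_1,\qquad K_0=j(\Lambda_\eta),\quad K_1=j(\Gamma_f).
\]
The component $K_0$ is the satellite, and $K_1$ is Legendrian isotopic to $M$. The short chords of $K$ are those of $\Lambda_\eta\cup\Gamma_f$, and have length $O(\delta)$. Each long chord lies near a chord $c$ of $M$ and has length $\ell(c)+O(\delta)$. We then say that it lies \emph{over} $c$.

\begin{lma}\label{short.lma}
Every disk on $K$ of area $O(\delta)$ lies in $\iota(\D)$. Composition with $\iota$ identifies the disks on $\Lambda_\eta\cup\Gamma_f$ in $T^\ast M$ with the disks on $K$ whose positive puncture is short.
\end{lma}

\begin{proof}
By monotonicity, a disk of area $O(\delta)$ stays within $O(\sqrt\delta)$ of its boundary. This proves the first statement. It also shows that all disks on $\Lambda_\eta\cup\Gamma_f$ in $T^\ast M$ lie in $\D$.

If the positive puncture of a disk on $K$ is short, then all its punctures are short, and its boundary lifts to a loop in $\D$. Let $\mathcal N\to\iota(\D)$ be the covering associated with the image of $\pi_1(M)$. A loop which changes branch once at a double point does not lie in this subgroup, so $\iota$ lifts to an embedding $\D\subset\mathcal N$. The disk lifts to $\mathcal N$ with its boundary in $\D$. By monotonicity in $\mathcal N$, the lifted disk lies in $\D$.
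\end{proof}

Corresponding disks have the same linearized operators. With the same spin structures and capping operators, they have the same signs.

We give $\A(K)$ coefficients in $\kk[H]$ as follows. Project the boundary of a disk to $M$, close it up at each long puncture over $c$ by a fixed capping path of $c$, and take the homology class. Since $H_1(K_i)\cong H$, on each component this is the convention of \cite{ees4} for a suitable choice of capping paths.

The map $H_1(M)\to H_1(\iota(\D))$ is injective. By Lemma \ref{short.lma}, a disk therefore has class $0$ in each of the following cases:
\begin{itemize}
\item all its punctures are short;
\item its positive puncture and one negative puncture lie over the same $c$, so that it has area $O(\delta)$ and its other punctures are short.
\end{itemize}

By Proposition \ref{cocycle.prop}, both components induce the same Maslov class on $H$ as $M$ does. So the index formula makes $\A(K)$ a graded DGA in which pure chords have their usual degrees. The degrees of forward chords are defined up to a common shift, which we normalize as in Proposition \ref{cocycle.prop}.

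The short chords of $K_0$ generate $\A(\Lambda_\eta)\otimes\kk[H]$. By Proposition \ref{retract.prop} and Lemma \ref{trivial.lma}, $\A(\Lambda_\eta)$ has a graded augmentation $\eps$, and
\begin{equation}\label{eps.eq}
\A(K_0)\sim\A(K_0)_\eps.
\end{equation}
Let $\xi$ and the spin structure on $K_1$ be given by Proposition \ref{cocycle.prop} for this $\eps$.

\subsection{Cancelling the long chords}\label{cyl.sec}

Fix a chord $c$ of $M$. Index the sheets of $\Lambda$ over $c^-$ by $a$, and those over $c^+$ by $b$. Apart from backward chords, the chords over $c$ and the chords in the clusters of $c^\pm$ are as follows, with lengths given up to $O(\eta^2)$.
\[
\begin{array}{lll}
c_{ab} & \text{from sheet $a$ to sheet $b$} & \ell(c)+\eta(h_b-h_a)\\
\hat c_a & \text{from sheet $a$ to $K_1$, long} & \ell(c)+\delta-\eta h_a\\
c' & \text{from $K_1$ to $K_1$} & \ell(c)\\
u_a & \text{from sheet $a$ to $K_1$, short} & \delta-\eta h_a\\
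v_b & \text{from sheet $b$ to $K_1$, short} & \delta-\eta h_b
\end{array}
\]
By genericity, the differences $h_b-h_a$ are distinct. Let $X_c$ and $Y_c$ be the $\kk$-spans of the $c_{ab}$ and of the $\hat c_a$.

Set the backward chords equal to zero and substitute $\eps$ for the short pure chords. Call a word \emph{lower} if all its long letters lie over chords of $M$ shorter than $c$. By the area formula, any word in the differential of a chord over $c$ is either lower, or has exactly one long letter, which lies over $c$. In the second case its coefficient is in $\kk$, as seen above. Hence, modulo lower words,
\begin{equation}\label{lin.eq}
\pa c_{ab}=dc_{ab},\qquad \pa c'=0,\qquad
\pa\hat c_a=d\hat c_a+\mu^+(\hat c_a)+\mu^-(\hat c_a).
\end{equation}
Here $d$ is a $\kk$-linear differential on each of $X_c$ and $Y_c$. The term $\mu^+$ collects the words made of some $c_{a'b'}$ and a short forward chord. The term $\mu^-$ collects the words made of a short forward chord and $c'$.

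Every short forward chord has length at least $\delta-O(\eta)$, so the disks defining $\mu^\pm$ have area $O(\eta)$. In such a disk, an arc on $K_1$ joins the short forward chord to a point near $c^\pm$. The part of $K_1$ over a small sphere about $c^\pm$ is a barrier, so the short chord lies in the cluster of $c^\pm$. Thus
\[
\mu^+\colon Y_c\to X_c\otimes C_{c^+},\qquad
\mu^-\colon Y_c\to C_{c^-}\otimes\kk c',
\]
and these are chain maps, up to sign, because $\pa^2=0$.

\begin{lma}\label{qis.lma}
The maps $(1\otimes\xi)\mu^+\colon Y_c\to X_c$ and $(\xi\otimes1)\mu^-\colon Y_c\to\kk c'$ are quasi-isomorphisms.
\end{lma}

\begin{proof}
Put $\vartheta=\arctan2\delta$. Near $\Pi(c)$, the sheets of $K_0$ and $K_1$ over $c^-$ have angles $0$ and $\vartheta$. Those over $c^+$ have angles $\pi/2$ and $\pi/2+\vartheta$.

By the table of lengths, $u_{a'}\otimes c'$ occurs in $\mu^-(\hat c_a)$ only if $h_{a'}\ge h_a$. For $a'=a$ its coefficient is $\pm1$, by Lemma \ref{triangle.lma} with angles $0<\vartheta<\pi/2+\vartheta$. So $\mu^-$ is an isomorphism. Since $\xi$ is a quasi-isomorphism on $C_{c^-}$, the statement for $\mu^-$ follows.

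For $\mu^+$, pass to the adjoint chain map
\[
Y_c\otimes C_{c^+}^\ast\to X_c.
\]
The generator $c_{a'b'}$ occurs in the image of $\hat c_a\otimes v_b^\ast$ only if $h_{b'}-h_{a'}\le h_b-h_a$. Equality means $(a',b')=(a,b)$. In that case the coefficient is $\pm1$, by Lemma \ref{triangle.lma} with angles $0<\pi/2<\pi/2+\vartheta$. So the adjoint is an isomorphism. The cocycle $\xi$ defines a homotopy equivalence $\kk\to C_{c^+}^\ast$, and $(1\otimes\xi)\mu^+$ is, up to sign, the composite $Y_c\to Y_c\otimes C_{c^+}^\ast\to X_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sat.thm}]
In $\A(K)$ set the backward chords equal to zero, substitute $\eps$ for the short pure chords, and substitute $\xi$ for the short forward chords. Since $\xi$ is a chain map of degree zero, the result is a DGA $\B$. Its generators are the $c_{ab}$, $\hat c_a$, and $c'$. It contains $\A(K_0)_\eps$, generated by the $c_{ab}$, and $\A(K_1)$, generated by the $c'$.

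Starting from $\A(K_1)$, adjoin the modules $Y_c\oplus X_c$ one at a time, in order of increasing $\ell(c)$. By \eqref{lin.eq}, the differential on $Y_c\oplus X_c$ is that of the cone of $(1\otimes\xi)\mu^+$, plus terms in the algebra already constructed. By Lemmas \ref{qis.lma} and \ref{top.lma}, each step is a stabilization up to tame isomorphism. Hence $\A(K_1)\sim\B$.

Starting instead from $\A(K_0)_\eps$, adjoin the modules $Y_c\oplus\kk c'$ in the same order. The linear part is now the cone of $(\xi\otimes1)\mu^-$, and the same lemmas give $\A(K_0)_\eps\sim\B$. With \eqref{eps.eq} we obtain
\[
\A(K_0)\sim\A(K_0)_\eps\sim\B\sim\A(K_1)\sim\A(M).\qedhere
\]
\end{proof}

\begin{rmk}\label{link.rmk}
If $L$ is disconnected, choose the tubes and a meridian for each component, and apply Section \ref{pattern.sec} to each component separately. In this section $K_0$ and $K_1$ are then links, and a chord $c$ may join different components of $M$. The argument is otherwise unchanged, with the $\Z_2$-grading that \cite{ees4} uses for links.
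\end{rmk}

\section{Applications}\label{app.sec}

Theorem \ref{main.thm} turns every invariant of the stable tame isomorphism class into an obstruction to the existence of contact homeomorphisms. We record this for the two applications in \cite[Section 5]{ees4}.

\subsection{Local knotting}

Legendrian submanifolds of $\R^{2n+1}$ can be placed in a Darboux ball of $P\times\R$ without changing their DGAs \cite[Section 5.2]{ees4}. The infinite families of spheres constructed in \cite{ees1} are distinguished by their graded DGAs. Theorem \ref{main.thm} therefore gives the following.

\begin{cor}
Let $n>1$, and suppose that $c_1(P)=0$ and $H_1(P)$ is free, so that DGAs are $\Z$-graded. Then $P\times\R$ contains infinitely many Legendrian spheres with the same classical invariants, no two of which are related by a contact homeomorphism.
\end{cor}

\subsection{Conormal lifts}

The unit conormal bundle of a closed submanifold of $\R^{n+1}$ is a closed Legendrian submanifold of $J^1(S^n)$. Applying Theorem \ref{main.thm} with $P=T^\ast S^n$ gives the following.

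\begin{cor}
If the conormal lifts of two closed submanifolds of $\R^{n+1}$ are related by a contact homeomorphism of $J^1(S^n)$, then their contact homology DGAs are stable tame isomorphic, in the sense of Theorem \ref{main.thm}.
\end{cor}

\end{document}
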